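# Charge excitations in an N-leg Hubbard ladder: a proof of the Mott gap at every coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the half-filled Hubbard ladder, with any number of legs and real bipartite hopping, is a Mott insulator for every repulsion $U>0$. Adding or removing $q$ electrons costs at least a constant times $|q|$, uniformly in the length of the ladder and in the transverse hopping $t_\perp$. For three legs with open transverse boundary conditions, this excludes the conducting phase, and the Mott transition in $t_\perp$, obtained in an early renormalization-group study. For $U<0$ the same proof gives a spin gap at every chemical potential, with open or periodic transverse boundary conditions.

PACS numbers: 71.10.Fd, 71.27.+a, 71.30.+h

---

Ladders of interacting fermions lie between the single chain, for which exact results abound, and the plane, for which there are very few. They are the natural place to ask which one-dimensional phenomena survive hopping between chains. One of the most basic is the Mott gap. According to the Bethe-ansatz solution [1], the half-filled Hubbard chain is insulating however weak the repulsion $U$. With more legs integrability is lost, and the umklapp process responsible for the gap competes with many interband processes.

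This competition has mostly been studied with the weak-coupling renormalization group (RG). For three legs with open transverse boundary conditions, Arrigoni [2] found at one loop that umklapp scattering on the middle band is suppressed for $t_\perp/t\gtrsim0.86$. He concluded that the half-filled ladder conducts there, and undergoes a Mott transition when $t_\perp$ is lowered. The method was later extended to $N$ legs [3], and further RG work at half filling [4] arrived instead at an insulator. These calculations infer the phase from a flow that leaves the perturbative region, so they do not establish a gap.

On the rigorous side, Lieb's spin-reflection positivity [5] gives a bounded charge susceptibility [6]. It also shows that the charge gap is at least the spin gap [7], which is however expected to vanish for odd $N$, and that superconducting order is absent [8]. The closest result to ours is due to Grover [9]. He proved a charge gap on any graph for $U>2(1+\sqrt2)\|t\|$, where $\|t\|$ is the norm of the matrix of hopping magnitudes. For the isotropic three-leg ladder this requires $U\gtrsim16.5\,t$.

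In this paper we remove the restriction on $U$ for bipartite ladders of any width. The mechanism is the one Polyakov identified in non-Abelian sigma models [10]: fluctuations on every scale reduce the response to a slowly varying field. As in the recent work on the classical $O(n)$ model [11], in particular Li's proof, we make this response small at one scale and then use a Peierls argument. The classical model has a local positive weight, whereas ours is a nonlocal fermion determinant. We make up for this with the finite speed of propagation.

To be definite, label the sites by $r=(x,y)$, with rung index $x=0,\dots,L-1$ and leg index $y=1,\dots,N$, and let

$$H=\sum_{r,r',\sigma}t_{rr'}c^\dagger_{r\sigma}c_{r'\sigma}+U\sum_r\big(n_{r\uparrow}-\tfrac12\big)\big(n_{r\downarrow}-\tfrac12\big).\tag{1}$$

The matrix $t$ is real and symmetric, vanishes for $|x-x'|>1$, and obeys $|t_{rr'}|\le1$ for $|x-x'|=1$. Its entries within a rung, which include $t_\perp$ and the chemical potential, are arbitrary. Let $E_0$ be the lowest eigenvalue of $H$ on the whole Fock space.

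**Theorem.** *For every $N$ and every $U<0$ there is $\gamma>0$, depending only on $N$ and $|U|$, such that*

$$H-E_0\ge\gamma\,S^3_{\rm tot}.\tag{2}$$

*For $U>0$ and bipartite $t$, the lowest energy $E(n)$ with $n$ electrons satisfies*

$$E(NL+q)-E(NL)\ge\tfrac12\gamma\,|q|.\tag{3}$$

By rotation invariance, (2) says that a multiplet of spin $S$ costs at least $\gamma S$. The particle-hole transformation of the down spins [12] reverses $U$ and maps $q$ to $2S^3_{\rm tot}$, so (3) follows from (2). From now on $U<0$, and constants $C,c>0$ depend only on $N$ and $U$ unless stated otherwise.

We begin with two bounds on the response to static fields. Let $\mathbf S_x$ be the total spin of rung $x$, and put $S^a(f)=\sum_xf(x)S^a_x$. Up to a constant the interaction is $\frac23|U|\sum_r\mathbf S_r^2$. This equals $2u\sum_x\mathbf S_x^2$ plus a sum of squares, with $u=|U|/3N$.

Call a Hamiltonian $H'$ *admissible* if it is the sum of a real spin-independent one-body term, a constant, $u\sum_x\mathbf S_x^2$, and squares of real linear combinations of spin operators. In the Trotter formula, write each factor $e^{-\delta X^2}$ as a Gaussian average of $e^{i\phi X}$. Every resulting product is the second quantization of a matrix $\mathsf M$ that commutes with time reversal. The eigenvalues of $\mathsf M$ form conjugate Kramers pairs, so the trace $\det(1+\mathsf M)$ is nonnegative [13].

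Completing the square shows that a real field $\mathbf b_x$ multiplies these weights only by phases and a constant. Writing $E(H')$ for the ground-state energy, we obtain the Gaussian domination of Kubo and Kishi [6],

$$H'+\sum_x\mathbf b_x\cdot\mathbf S_x\ge E(H')-\frac1{4u}\sum_x|\mathbf b_x|^2.\tag{4}$$

Next, twisting the hopping between rungs $x$ and $x+1$ by $e^{i\boldsymbol\alpha_x\cdot\boldsymbol\sigma/2}$ changes $H$ by $\boldsymbol\alpha_x\cdot\mathbf J_x+O(|\boldsymbol\alpha_x|^2)$, where $\mathbf J_x$ is the spin current. On an open ladder all such twists can be removed by rotating the rungs. Therefore

$$H+\sum_x\boldsymbol\alpha_x\cdot\mathbf J_x\ge E_0-C\sum_x|\boldsymbol\alpha_x|^2.\tag{5}$$

The central step is to improve (4) at long distances. Fix a smooth real $\zeta$, supported in $(-1,1)$, with $\sum_k\zeta(s-k)^2=1$. Set $f_k(x)=\zeta(x/\ell-k)$ and $\lambda=u/2\ell$. If $\Lambda$ is a set of integers that are congruent modulo 4, then

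$$H_\Lambda=H-\lambda\sum_{k\in\Lambda}S^3(f_k)^2$$

is admissible, because these $f_k$ have disjoint supports and $\lambda\sum_xf_k^2\le u$. We claim that *for every $\varepsilon>0$ and all $\ell\ge\ell_0(\varepsilon,N,U)$,*

$$H_\Lambda\ge E_0-\lambda\varepsilon|\Lambda|.\tag{6}$$

The proof of (6) occupies Eqs. (7)–(18). We then turn it into a bound for slowly varying fields, Eq. (19), and deduce the gap.

Let $\rho$ be the normalized projector on the ground space of $H_\Lambda$. Since $E_0\le\mathrm{Tr}\,\rho H$, it suffices to show that $\mathrm{Tr}\,\rho S^2\le\varepsilon$, where $S=S^3(f)$ and $f=f_k$ for some $k\in\Lambda$. Put

$$K_0=H_\Lambda-E(H_\Lambda),\qquad K=K_0+\lambda S^2.$$

The operator $K$ is admissible and nonnegative. Within distance $2\ell$ of the support of $f$ it contains only the terms of $H$.

Every normalized ground state $\Omega$ of $H_\Lambda$ obeys

$$\langle\Omega,S^4\Omega\rangle\le C,\qquad\langle S\Omega,KS\Omega\rangle\le C/\ell.\tag{7}$$

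This follows by Herbst's argument. For real $|z|\le1$, the operator $e^{zS}K_0e^{-zS}$ annihilates $e^{zS}\Omega$ and has Hermitian part $K_0+O(z^2/\ell)$. The mean of $K_0$ in the state $e^{zS}\Omega$ is thus at most $Cz^2/\ell$. By (4), $\pm S\le\ell K_0+C$, so the derivative of $\log\|e^{zS}\Omega\|$ is bounded. This gives the first inequality. Letting $z\to0$ gives the second with $K_0$ in place of $K$, and the first bounds the difference.

We now pass to a short window of imaginary time. By the Lieb-Robinson bound [14], there is a velocity $v=v(N)$ with the following property. An even operator $X$, evolved with $K$ for a real time at most $d/v$, commutes with any even $X'$ at distance at least $d$, up to $C\|X\|\|X'\||\mathrm{supp}X|e^{-cd}$. This holds provided the $d$-neighborhood of $\mathrm{supp}X$ avoids the remaining terms $S^3(f_k)^2$. Terms acting within a rung do not affect $v$.

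Fix a large $W$ and let $T=\ell/vW$. Until (6) is proved, we measure time in units of $T$ and absorb $T$ into $K$. We measure $x$ from the center of $f$ in units of $vT$, and set $\|g\|^2=(vT)^{-1}\sum_x|g(x)|^2$. Thus $f$ is supported in $[-W,W]$. All spatial profiles below are supported in $[-W-4,W+4]$.

An *insertion* with time profile $w$, and a time-ordered correlation, are defined by

$$X[w]=\int_0^1w(\tau)\,e^{\tau K}Xe^{-\tau K}d\tau,\qquad\langle\cdots\rangle=\frac{\mathrm{Tr}(\rho\,e^{-K}\,\mathcal T\cdots)}{\mathrm{Tr}(\rho\,e^{-K})}.$$

We write $S^a(g,w)$ for $S^a(g)[w]$. Fix a smooth real $\chi$, supported in $[\frac13,\frac23]$, with $\int\chi^2=1$. Then

$$\mathrm{Tr}\,\rho S^2=G+O(W^{-1/2}),\qquad G=\big\langle S^3(f,\chi^2)^2\big\rangle.\tag{8}$$

Indeed, $K\ge T\lambda S^2$ and $K\Omega=T\lambda S^2\Omega$. Together with (7) and $(1-e^{-s})^2\le s$, these give, for $0\le\tau\le1$,

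$$\|S(1-e^{-\tau K})\Omega\|^2\le\frac{\|K\Omega\|^2}{T\lambda}\le\frac CW,\qquad\|(1-e^{-\tau K})S\Omega\|^2\le\frac CW.$$

Also $\mathrm{Tr}\,\rho e^{-K}\ge1-C/W\ge\frac12$. All the exponentials in $G$ can therefore be dropped, which proves (8).

It remains to bound $G$ at fixed $W$. In doing so we let constants depend on $W$, and we use four properties of the correlations.

(a) *Size.* For real $z$, (4) gives $K+zS^a(g)\ge-Cz^2\|g\|^2$. For smooth $g$, Taylor expansion of $e^{-izS^a(g)}Ke^{izS^a(g)}\ge0$ gives $K+iz[K,S^a(g)]\ge-Cz^2\|g'\|^2$. An ordered exponential with generator $-\mathcal K(\tau)$ has norm at most $\exp(-\int\inf\mathrm{spec}\,\mathrm{Re}\,\mathcal K)$. Share $K$ equally among the sources and apply Cauchy's formula in their amplitudes. A correlation of at most four insertions is then bounded by $C$ times the product of their sizes, which are $\|g\|\|w\|$ for $S^a(g)$ and $\|g'\|\|w\|$ for $[K,S^a(g)]$. The same holds if some operators $X$ are replaced by $X_s=e^{isK}Xe^{-isK}$.

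(b) *Positivity.* The field $\phi$ that decouples $u\sum_x\mathbf S_x^2$ inside the window has a positive distribution. This is because $K$ and $H_\Lambda$ are admissible and $\rho$ is a limit of Gibbs states of $H_\Lambda$. An imaginary source $iS(h)$, where $h=h^a_x(\tau)$ is real and $S(h)=\sum_{x,a}S^a_x[h^a_x]$, merely shifts $\phi$. Undoing the shift yields real random variables $\Phi(h)$, linear in $h$, with

$$\mathbb E\,e^{\Phi(h)}=e^{\kappa(h,h)/2}\big\langle e^{iS(h)}\big\rangle,\qquad\kappa=v/2u.\tag{9}$$

The Trotter limit exists because these Laplace transforms converge for all $h$. We extend $\Phi$ and $(h,h)$ to complex $h$ by linearity and bilinearity, and use the notation $\Phi^a(g,w)$ as for $S$. For real $h$ the right side of (9) is at most $2e^{\kappa\|h\|^2/2}$. Hence $\|\Phi(h)\Phi(\tilde h)\|_{\mathbb E}\le C\|h\|\|\tilde h\|$, where $\|Y\|_{\mathbb E}^2=\mathbb E|Y|^2$.

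(c) *Equation of motion.* If $w$ vanishes near $\tau=0$ and $\tau=1$, integration by parts gives

$$\Big\langle X[w']\prod_iX_i[w_i]\Big\rangle=-\Big\langle[K,X][w]\prod_iX_i[w_i]\Big\rangle-\sum_i\Big\langle[X,X_i][ww_i]\prod_{j\ne i}X_j[w_j]\Big\rangle.\tag{10}$$

(d) *High frequencies do not cross empty space.* Take at most four insertions as in (a), with bounded spatial norms. Let their time profiles be $\chi_i(\tau)e^{i\nu_i\tau}$, with fixed smooth envelopes $\chi_i$ supported in $[\frac13,\frac23]$. Suppose they form two groups at distance at least $d$, where $0<d\le1$, and let $\nu$ be the total frequency of the first group. Then

$$|\langle\cdots\rangle|\le C\big(e^{-|\nu|d}+|\nu|^{-8}\big)+o(1)\qquad(\ell\to\infty).\tag{11}$$

To prove this, shift the times in the first group by $is$, with $\nu s\ge0$ and $|s|\le d$. That is, replace $X_i$ by $(X_i)_s$, $e^{i\nu_i\tau}$ by $e^{i\nu_i(\tau+is)}$, and $\chi_i$ by $\tilde\chi_i=\sum_{p\le8}\chi_i^{(p)}(\tau)(is)^p/p!$. By (a), the shifted correlation is $O(e^{-|\nu s|})$.

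By (10), its $s$-derivative consists of two kinds of terms. Those containing $(\partial_s-i\partial_\tau)\tilde\chi_i$ are $O(s^8e^{-|\nu s|})$. The others contain commutators. These cancel in pairs within the first group, and between the groups they are at most a power of $T$ times $e^{-cdT}$. Integration over $s$ gives (11). We shall use finitely many scales, fixed before $\ell\to\infty$, and omit the $o(1)$ terms, which are uniform in $L$, $t$ and $\Lambda$.

With these tools we build, at each scale, a real random variable that acts on the other scales like the imaginary operator $-iS^3(f,\chi^2)$. For $n\ge3$ let

$$\omega_n=10^n,\qquad R_n=100\,n/\omega_n,\qquad w_\nu(\tau)=\chi(\tau)e^{i\nu\tau}.$$

Cover $[-W,W]$ by consecutive intervals $I$ of length $R_n$. Let $f_I$ be the restriction of $f$ to $I$, and let $F_I$ be the indicator of $I$ enlarged by $R_n$ on both sides.

Fix a real, even, normalized Schwartz function $\psi$ with Fourier transform supported in $1\le|\nu|\le2$. Put $\psi_n(\tau)=\sqrt{\omega_n}\,\psi(\omega_n\tau)$. Then $p_n=\hat\psi_n^2/2\pi$ is an even probability density on $\omega_n\le|\nu|\le2\omega_n$. Define

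$$Q_n=\sum_IQ_I,\qquad Q_I=\int d\nu\,p_n(\nu)\,\Phi^1(f_I,w_\nu)\,\Phi^2(F_I,w'_{-\nu}).\tag{12}$$

These variables are real; they are smoothed versions of Lévy's stochastic area. We shall show that

$$\mathbb E\,Q_nQ_m=-G+O(1/\omega_m)\qquad(n>m),\tag{13}$$

$$\mathbb E\,Q_n^2\le Cn.\tag{14}$$

Many real random variables cannot all be strongly anticorrelated. With $\mathcal L=\sum_{n=3}^{n_1}1/n$, and since $|G|\le C$ by (a), these estimates give

$$0\le\mathbb E\Big(\sum_{n=3}^{n_1}\frac{Q_n}n\Big)^2\le C\mathcal L-G\mathcal L^2.$$

Thus $G\le C/\mathcal L$, and the harmonic series diverges. Choosing first $W$, then $n_1$, and then $\ell$ large, we obtain (6) from (8).

To derive (13) and (14), call a correlation *$n$-small* if (11) applies with $d\ge R_n/4$ and $|\nu|\ge0.8\,\omega_n$. The bound in (11) is then $O(\omega_n^{-8})$. A profile $w'_{-\nu}$ is a combination of two profiles allowed in (d), and costs an extra factor $O(|\nu|)$.

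Let $P(x)$ be smooth, equal to 1 on $[-W-3,W+3]$, and zero outside $[-W-4,W+4]$. By (10), an insertion $S^2(P,w'_{-\nu})$ can be traded for the substitutions

$$S^1(g,w)\to iS^3(g,ww_{-\nu}),\qquad S^3(g,w)\to-iS^1(g,ww_{-\nu}),\tag{15}$$

made in one other insertion at a time and summed. There is also a term containing $[K,S^2(P)]$. In every use below this operator lies at distance at least 1 from the other insertions, so that term is $n$-small when $\nu$ belongs to scale $n$.

Consider first $n>m$. By (9), $\mathbb E\,Q_nQ_m$ is the average over $p_n(\nu)p_m(\mu)$ of

$$\sum_{I,I'}\big\langle S^1(f_I,w_\nu)\,S^2(F_I,w'_{-\nu})\,S^1(f_{I'},w_\mu)\,S^2(F_{I'},w'_{-\mu})\big\rangle,\tag{16}$$

plus terms coming from the Gaussian factor. Those contain the time integral of a smooth envelope times $e^{\pm i(\nu+\mu)\tau}$, and decay faster than any power of $\omega_n$.

We replace $F_I$ by $P$ in (16). To bound the error, split $P-F_I$ into its left and right parts, and cut the last two insertions into cells of length $R_n/10$. Between $I$ and either part of $P-F_I$, two cells leave an empty stretch of length at least $R_n/4$. The insertions on the side of $I$ have total frequency at least $\omega_n-2\omega_m\ge0.8\,\omega_n$ in modulus, so each term is $n$-small. There are $O(\omega_n^4)$ terms, and the time derivatives cost $O(\omega_n^2)$. The total error is $O(\omega_n^{-2})$.

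We can now sum over $I$ and apply (15), which leaves

$$i\sum_{I'}\Big\langle\big[S^3(f,\chi^2)S^1(f_{I'},w_\mu)+S^1(f,w_\nu)S^3(f_{I'},w_\mu w_{-\nu})\big]\,S^2(F_{I'},w'_{-\mu})\Big\rangle.$$

No large factor from scale $n$ remains. We replace $F_{I'}$ by $P$ in the same way, cutting $f$ into cells of length $R_m/10$. The group containing the part of $P-F_{I'}$ has frequency $-\mu$ or $\nu-\mu$. Each of the $O(\omega_m^2)$ error terms is therefore $m$-small.

Summing over $I'$ and applying (15) again gives $-G$ and three other terms. Each is, up to sign, of the form $\langle S^a(f,w)S^a(f,\tilde w)\rangle$, where $w$ has frequency at least $\omega_m$ in modulus. Such a $w$ is the derivative of a profile of norm $O(1/\omega_m)$, plus a remainder of the same order. By (10) and (a) the three terms are $O(1/\omega_m)$. This proves (13).

For (14), sort the intervals into three classes by their position modulo 3. Within a class the $F_I$ are disjoint. For $I\ne I'$ in one class, $\mathbb E\,Q_IQ_{I'}$ is thus the average of a single term of (16), with $m=n$.

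Again replace $F_I$ by $P$, apply (15), and do the same for $F_{I'}$. One of the resulting terms is $-\langle S^3(f_I,\chi^2)S^3(f_{I'},\chi^2)\rangle$. In all the others, one of $S^1(f_I,w_\nu)$, $S^1(f_{I'},w_\mu)$ or $[K,S^2(P)]$ lies at distance at least $R_n$ from the remaining insertions. They are $n$-small and add up to $O(\omega_n^{-4})$. The sum of the main terms over $I\ne I'$ is $O(\|f\|^2)$, by (a) applied to the full double sum and to its diagonal. Since $\omega_n\|F_I\|^2\le Cn$, (14) now follows from

$$\mathbb E\,Q_I^2\le C\omega_n\|f_I\|^2\|F_I\|^2.\tag{17}$$

The triangle inequality would give (17) only with $\omega_n^2$. The missing factor comes from time reflection. Normalize $f_I$ and $F_I$ to unit norm and drop them from the notation. Let $w^+$ and $w^-$ be real normalized profiles, even and odd respectively, supported in a slab $|\tau|\le\Delta/2\le\frac14$. Denote translation by $s$ with a subscript, and put $Y_s=\Phi^1(w^+_s)\Phi^2(w^-_s)$. We claim that

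$$\Big\|\int ds\,\chi(s)^2\,Y_s\Big\|_{\mathbb E}\le C\sqrt\Delta.\tag{18}$$

Write $e^{zY_s}$ as the average of $\exp[\sqrt z(\xi\Phi^1+\bar\xi\Phi^2)]$ over a standard complex Gaussian $\xi$. By (9), inserting $e^{zY_s}$ replaces the evolution across the slab by an operator $V(z)$. By the norm bound in (a), $V(z)$ is analytic and bounded for complex $|z|\le c$. Hence

$$V(z)=V_0+zV_1+O(z^2),\qquad V_0=e^{-\Delta K},\qquad\|V_1\|\le C.$$

Taking the adjoint reflects time in the slab, so $V_1^\dagger=-V_1$. Write $V_0=1-D$, with $0\le D\le1$. For small real $z$,

$$V(z)^\dagger V(z)\le1-D+z(V_1D-DV_1)+Cz^2\le1+C'z^2,$$

because $z(V_1D-DV_1)\le D^2+z^2\|V_1\|^2$.

For disjoint slabs it follows that $\mathbb E\exp(z\sum_jc_jY_{s_j})\le2\exp(Cz^2\sum_jc_j^2)$, as long as all $|zc_j|$ are small. Taking $z=\pm c(\sum_jc_j^2)^{-1/2}$ gives $\|\sum_jc_jY_{s_j}\|_{\mathbb E}^2\le C\sum_jc_j^2$. Now choose $s_j=s_0+j\Delta$ and $c_j=\chi(s_j)^2$, and integrate over $0\le s_0<\Delta$. This proves (18).

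To apply it, use Fourier transformation to rewrite (12) as

$$Q_I=\int ds\,\Phi^1(\chi\psi_{n,s})\,\Phi^2\big((\chi\psi_{n,s})'\big).$$

Let $\tilde\psi$ be $\psi_n$ times a fixed even cutoff, supported in $[-\frac14,\frac14]$ and equal to 1 near 0. Replace $\chi\psi_{n,s}$ by $\chi(s)\tilde\psi_s$. The two profiles have norms $O(1)$ and $O(\omega_n)$, and change by $O(1/\omega_n)$ and $O(1)$, with rapid decay for $s\notin[0,1]$. So $Q_I$ changes by $O(1)$ in $\|\cdot\|_{\mathbb E}$.

Next split $\tilde\psi$ dyadically into smooth even pieces $\psi^{(k)}$, $k\ge0$, supported in $|\tau|\le2^k/\omega_n$. They obey $\|\psi^{(k)}\|\le C4^{-k}$, and their derivatives are odd, with norm at most $C\omega_n4^{-k}$. Applying (18) to each pair of pieces gives

$$\|Q_I\|_{\mathbb E}\le C+C\sum_{k,k'}\big(2^{\max(k,k')}/\omega_n\big)^{1/2}\,\omega_n4^{-k-k'}\le C\sqrt{\omega_n}.$$

This is (17), and the proof of (6) is complete.

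We return to lattice units and convert (6) into a bound for slowly varying fields. *Given $R$, for every sufficiently large integer $M$ there is an integer $\ell$ with the following property.* Put $\ell_\tau=M\ell$ and $\ell_x=M^2\ell$, and divide the ladder into segments of $\ell_x$ rungs. Let the real fields $\mathbf b$ and $\boldsymbol\alpha$ be supported on $j$ segments, with $|\boldsymbol\alpha_x|\le R/\ell_x$. On each segment let either

(i) $|\mathbf b_x|\le R/\ell_\tau$ and $|\mathbf b_{x+1}-\mathbf b_x|\le R/\ell_\tau\ell_x$, or

(ii) $|\mathbf b_x|\le1/M\ell_\tau$.

Then

$$H-E_0+\sum_x(\mathbf b_x\cdot\mathbf S_x+\boldsymbol\alpha_x\cdot\mathbf J_x)\ge-j/\ell_\tau.\tag{19}$$

Here we may assume that $\ell_x$ divides $L$, since adding decoupled rungs does not affect (2).

To prove (19), add up (6) over the three spin axes and the four residue classes. For any set $\Lambda$ this gives

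$$12(H-E_0)\ge\lambda\sum_{k\in\Lambda}\mathbf S(f_k)^2-3\lambda\varepsilon|\Lambda|.$$

The relation $[S^1(f),S^2(f)]=iS^3(f^2)$ and its rotations imply $\mathbf b\cdot\mathbf S(f^2)\ge-|\mathbf b|\,\mathbf S(f)^2$ for a constant vector $\mathbf b$.

Let $\Lambda$ consist of the $k$ for which $f_k$ is supported inside one of the $j$ segments of type (i), so that $|\Lambda|\le jM^2$. Put $\tilde{\mathbf b}_x=\sum_{k\in\Lambda}\mathbf b_{k\ell}f_k(x)^2$. For large $M$ we have $R/\ell_\tau\le\lambda/36$, and hence

$$\tfrac13(H-E_0)+\sum_x\tilde{\mathbf b}_x\cdot\mathbf S_x\ge-C\varepsilon M^3j/\ell_\tau.$$

On a segment of type (i), $|\mathbf b-\tilde{\mathbf b}|$ is at most $2R/\ell_\tau$ within $2\ell$ of the ends, and at most $R\ell/\ell_\tau\ell_x$ elsewhere. Including the segments of type (ii), both $\sum|\mathbf b-\tilde{\mathbf b}|^2$ and $\sum|\boldsymbol\alpha|^2$ are at most $C(1+R^2)j/M\ell_\tau$. Apply (4) and (5) to these two fields, each with one of the remaining thirds of $H-E_0$. Taking $M$ large and $\varepsilon=M^{-4}$ proves (19).

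Inequality (19) is not yet a gap, because its right side grows with the region covered by the field. The last step is a Peierls expansion that confines a uniform field to rare space-time blocks.

We couple $H-E_0$, during $0\le\tau\le\beta$, to a connection $\mathcal A$ with values in $sl(2,\mathbb C)$. Its time component adds $c^\dagger\mathcal A_\tau c$ on each rung, and its parallel transport twists the hopping between rungs. Let $g(x,\tau)$ be continuous and piecewise smooth, and let $\Gamma(g)$ denote its action on Fock space. Under $\mathcal A\to g^{-1}\mathcal Ag+g^{-1}dg$, the evolution operator $\mathcal W$ becomes $\Gamma(g|_{\tau=\beta})^{-1}\,\mathcal W\,\Gamma(g|_{\tau=0})$.

Tile space-time by $\ell_x\times\ell_\tau$ blocks, with $\beta$ a multiple of $\ell_\tau$. A block contains the rungs of one segment and the bonds to their right. Assign a number $\theta_e$ to every edge of the tiling, oriented along increasing $x$ or $\tau$. On a block $B$, with coordinates $(\xi_1,\xi_2)\in[0,1]^2$ and bottom, top, left and right edges $b,t,l,r$, set

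$$\mathcal A(\theta)=\tfrac i2\sigma^3\big\{[(1-\xi_2)\theta_b+\xi_2\theta_t]\,d\xi_1+[(1-\xi_1)\theta_l+\xi_1\theta_r]\,d\xi_2\big\}.\tag{20}$$

This connection has constant curvature, with flux $\varphi_B(\theta)=\theta_b+\theta_r-\theta_t-\theta_l$.

In $SU(2)$ a flux $4\pi$ can be unwound smoothly, by Dirac's belt trick. With $\mathbf n=(\sin\pi\xi_2,0,\cos\pi\xi_2)$, the map

$$\Theta=e^{i\pi\xi_1\mathbf n\cdot\boldsymbol\sigma}\,e^{i\pi\xi_1\sigma^3}$$

equals $e^{2\pi i\xi_1\sigma^3}$ on the bottom edge and 1 on the other three. For integer $m$, define $\mathcal A_m(\theta)$ by replacing $\theta_b$ with $\theta_b-4\pi m$ in (20) and then gauge transforming by $\Theta^m$. It has the same tangential boundary values as $\mathcal A(\theta)$.

To sum over $m$ analytically we use the weight

$$\varpi(\varphi)=\tfrac12[\tanh(\varphi+2\pi)-\tanh(\varphi-2\pi)].$$

It is analytic and exponentially decaying in the strip $|\mathrm{Im}\,\varphi|\le1$, and $\sum_m\varpi(\varphi-4\pi m)=1$.

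Let $\eta$ be a second, complex, set of edge variables. A *bare* block carries $\mathcal A(\eta)$. A *dressed* block carries $\mathcal A_m(\theta+\eta)$, and the evolution operator is summed over its $m$ with weight $\varpi(\varphi_B(\theta+\eta)-4\pi m)$. Let $\mathcal W_X(\theta,\eta)$ be the result when the blocks in $X$ are dressed and the rest are bare. The sums converge because $\Theta$ is unitary, so the evolution operators are bounded uniformly in $m$. Note that $\mathcal W_\emptyset(\theta,0)=e^{-\beta(H-E_0)}$.

These operators have two exact properties. First, let $h$ be a complex function on the vertices, equal to 0 on the line $\tau=0$ and to $h_\beta$ on the line $\tau=\beta$. Let $dh$ denote its differences along edges. Then

$$\mathcal W_X(\theta,dh)=e^{-ih_\beta S^3_{\rm tot}}\,\mathcal W_X(\theta,0).\tag{21}$$

To see this, interpolate $h$ bilinearly. Take $g=e^{ih\sigma^3/2}$ on bare blocks and $g=\Theta^{-m}e^{ih\sigma^3/2}\Theta^m$ on dressed ones. This $g$ is continuous because $\Theta$ is diagonal on block boundaries, and the fluxes do not change.

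Second, let $e$ be an edge, not on the lines $\tau=0,\beta$, that belongs only to dressed blocks. Then *$\mathcal W_X$ depends on $\theta_e$ and $\eta_e$ only through their sum, with period $4\pi$.* Indeed, a shift by $4\pi$ is compensated in the weight of each adjacent block by $m\to m\pm1$. The Abelian connections underlying the old and new $\mathcal A_m$ then have equal curvature. So the two are related by a gauge transformation that is diagonal on the boundary and equals 1 at the corners. Comparing tangential values shows that it equals $e^{2\pi is\sigma^3}$ along $e$, where $0\le s\le1$, and 1 on the other edges. It therefore extends continuously by 1 and leaves the evolution unchanged.

We now expand $\mathcal W_\emptyset(\theta,0)$ by writing, for every block,

$$\text{bare}=\text{dressed}+(\text{bare}-\text{dressed}).$$

Call a block *bad* when the second term is chosen. Let $\mathcal C$ be the set of bad blocks joined to the line $\tau=0$ or $\tau=\beta$ by chains of bad blocks sharing vertices. Let $\mathcal D$ consist of the vertices of $\mathcal C$ and of these two lines. Let $\partial\mathcal C$ be the set of blocks outside $\mathcal C$ that have a vertex in $\mathcal D$.

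The blocks of $\partial\mathcal C$ are dressed, and all blocks outside $\mathcal C\cup\partial\mathcal C$ can be summed back to bare. Denoting by a bar the uniform average over all $\theta_e\in[0,4\pi)$, we get

$$e^{-\beta(H-E_0)}=\sum_{\mathcal C}\sum_{X\subset\mathcal C}(-1)^{|X|}\,\overline{\mathcal W_{X\cup\partial\mathcal C}(\theta,0)}.\tag{22}$$

Set $\gamma=1/M\ell_\tau$ and multiply (22) by $e^{\beta\gamma S^3_{\rm tot}}$. For each $\mathcal C$, take $h=i\gamma\tau$ on $\mathcal D$ and $h=0$ elsewhere. By (21), the multiplication replaces $\eta=0$ by $\eta=dh$.

An edge with exactly one end in $\mathcal D$ belongs only to blocks of $\partial\mathcal C$. By periodicity and the average over $\theta$, we may therefore scale $\eta_e$ down to zero on all such edges without changing the result. During this deformation $|\mathrm{Im}\,\varphi_B|\le1/M$, so the weights remain analytic. What is left is $\eta_e=i/M$ on the time-like edges with both ends in $\mathcal D$, and $\eta_e=0$ on all others. *The field now acts only on $\mathcal C\cup\partial\mathcal C$.*

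To bound the term belonging to $\mathcal C$, fix $\theta$. Since the weights add up to 1, each bad block contributes a weighted sum over $m$ of differences between a bare block and one carrying $\mathcal A_m$. If $|m|>m_0$, we bound the two terms separately. If $|m|\le m_0$, we interpolate linearly between the two generators on that block, with a complex parameter $|z_B|\le z_0$. Cauchy's formula bounds the difference by $1/(z_0-1)$ times the supremum over $z_B$.

Consider the Hermitian part of the resulting generator at a fixed time. On blocks that are not interpolated, the hopping twists are unitary. We remove them by a static rotation of the rungs, which is constant across each interpolated block. The remaining field on the non-interpolated blocks is of type (ii).

On interpolated blocks the field is of type (i), and $|\boldsymbol\alpha_x|\le R/\ell_x$, with $R$ depending only on $m_0$ and $z_0$. The second-order terms of the twists add at most $CR^2/\ell_x\le1/\ell_\tau$ per block, for large $M$. By (19), every evolution operator that occurs has norm at most $e^{2(|\mathcal C|+|\partial\mathcal C|)}$.

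The term belonging to $\mathcal C$ is consequently at most $\delta^{|\mathcal C|}C_0^{|\mathcal C|+|\partial\mathcal C|}$, where $C_0\ge1$ is an absolute constant and

$$\delta=\sup_{|\mathrm{Re}\,\varphi|\le8\pi,\ |\mathrm{Im}\,\varphi|\le1}\Big[\frac1{z_0-1}\sum_{|m|\le m_0}|\varpi(\varphi-4\pi m)|+2\sum_{|m|>m_0}|\varpi(\varphi-4\pi m)|\Big].$$

If $|\mathcal C|=k$, then $|\mathcal C|+|\partial\mathcal C|\le9k+2L/\ell_x$. A fixed exploration starting from the two lines determines $\mathcal C$ by at most that many binary choices. Hence

$$\big\|e^{-\beta(H-E_0-\gamma S^3_{\rm tot})}\big\|\le\sum_{k\ge0}\delta^k(2C_0)^{9k+2L/\ell_x}.\tag{23}$$

Choose the absolute constants $m_0$ and $z_0$ so that $\delta(2C_0)^9\le\frac12$. This fixes $R$, then $M$ and $\ell$ through (19), and thus $\gamma$, all independently of $L$ and $t$. The right side of (23) is finite and independent of $\beta$. Letting $\beta\to\infty$ gives (2). ∎

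We can now return to the repulsive three-leg ladder. With open transverse boundary conditions it is bipartite, so (3) holds for all $U>0$ and all $t_\perp$. The charge gap $E(NL+1)+E(NL-1)-2E(NL)$ is at least $\gamma$, and the density stays at half filling over an interval of chemical potential of width $\gamma$.

Moreover, the ground states are pseudospin singlets [12]. The electron operator has pseudospin $\frac12$, while the density and the current have pseudospin 1. The one-particle spectral function therefore vanishes below $\gamma/2$, and the charge structure factor and the optical absorption vanish below $\gamma$. The conducting phase found in Ref. [2] at half filling does not exist, and neither does the transition at $t_\perp/t\approx0.86$. This confirms the insulating scenario of Ref. [4], and extends it to all couplings.

With periodic transverse boundary conditions, (3) applies for even $N$. The spin gap (2) of the attractive ladder holds for every $N$ and every chemical potential, including the frustrated three-leg tube.

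The result is insensitive to the details of the hopping. Translation invariance was never used, so disorder is allowed, provided $t$ stays bipartite when $U>0$. Hopping of finite range is covered by grouping rungs. A ladder that is periodic along the legs folds into an open one with $2N$ legs, and is covered as well.

In conclusion, we have proved that half-filled bipartite Hubbard ladders of any width are Mott insulators at every repulsion, and that attractive ladders have a spin gap at every attraction. Our $\gamma$ is far below the scale $e^{-\mathrm{const}/|U|}$ expected from the RG, because the sum over scales diverges only like the harmonic series. It also depends on $N$, so no statement follows for the square lattice. For $U>0$, the argument does not address the spin sector, the doped ladder, or the frustrated tube.

---

[1] E. H. Lieb and F. Y. Wu, Phys. Rev. Lett. **20**, 1445 (1968); arXiv:cond-mat/0207529.

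[2] E. Arrigoni, arXiv:cond-mat/9509145.

[3] H.-H. Lin, L. Balents, and M. P. A. Fisher, Phys. Rev. B **56**, 6569 (1997).

[4] U. Ledermann, K. Le Hur, and T. M. Rice, Phys. Rev. B **62**, 16383 (2000); U. Ledermann, arXiv:cond-mat/0103159.

[5] E. H. Lieb, Phys. Rev. Lett. **62**, 1201 (1989).

[6] K. Kubo and T. Kishi, Phys. Rev. B **41**, 4866 (1990).

[7] G.-S. Tian, Phys. Rev. B **58**, 7612 (1998).

[8] B. Fauseweh, arXiv:2612.34872.

[9] T. Grover, arXiv:2612.19847.

[10] A. M. Polyakov, Phys. Lett. B **59**, 79 (1975).

[11] OpenAI, *Exponential decay in two-dimensional classical O(n) models*, preprint (2026); J. Ding, F. Huang, and P. Yang, arXiv:2611.04908; R. Li, arXiv:2612.44513.

[12] H. Shiba, Prog. Theor. Phys. **48**, 2171 (1972); C. N. Yang and S. C. Zhang, Mod. Phys. Lett. B **4**, 759 (1990).

[13] C. Wu and S.-C. Zhang, Phys. Rev. B **71**, 155115 (2005).

[14] E. H. Lieb and D. W. Robinson, Commun. Math. Phys. **28**, 251 (1972); for fermions, B. Nachtergaele, R. Sims, and A. Young, Contemp. Math. **717**, 93 (2018).
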